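\documentclass[11pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\opt}{\mathsf{opt}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\eps}{\varepsilon}

\title{A $(6/5+\eps)$-Approximation for Two-Edge Connectivity\\ via Local Search}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The 2-edge-connected spanning subgraph (2-ECSS) problem asks for a smallest set of edges of a given graph that keeps all vertices connected after the failure of any one edge. We give a deterministic polynomial-time $(\frac65+\eps)$-approximation for every fixed $\eps>0$. The best ratio known before was $\frac{59}{48}+\eps\approx1.229$.

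The algorithm computes no 2-edge cover and has no gluing step. It is a local search that enforces only the cut constraints of vertex sets of bounded size, and the remaining constraints are repaired afterwards at negligible cost. The analysis moves a local optimum towards an optimal solution without changing its size, and then compares the two solutions through two complementary inequalities. We also show that $\frac65$ is the exact ratio of this search, however large a constant number of edges it may exchange in one step.
\end{abstract}

\tableofcontents

\section{Introduction}

A graph is 2-edge-connected (2EC) if it is connected and has no bridge. In the 2-ECSS problem the input is a 2EC graph $G$, and we look for a 2EC spanning subgraph of $G$ with as few edges as possible. This is one of the basic problems of survivable network design. It generalizes the Hamiltonian cycle problem and admits no PTAS unless $\mathrm{P}=\mathrm{NP}$~\cite{CL99,F98}.

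Every inclusion-wise minimal solution is a $2$-approximation. Khuller and Vishkin~\cite{KV94} obtained the ratio $3/2$, and Cheriyan, Seb\H{o}, and Szigeti~\cite{CSS01} obtained $17/12$. Seb\H{o} and Vygen~\cite{SV14} and Hunkenschr\"oder, Vempala, and Vetta~\cite{HVV19} reached $4/3$. All later algorithms start from a small 2-edge cover, cover its bridges, and glue its components. This approach gave $118/89+\eps$~\cite{GGJ23} and then $13/10+\eps$~\cite{KN23}. Garg, Hommelsheim, and Lindermayr~\cite{GHL24} achieved $5/4+\eps$ with their Pac-Man gluing, and merging their work with a concurrent one gave $5/4$~\cite{BGGHJL25}. Hommelsheim, Lindermayr, and Liu~\cite{HLL26} went below $5/4$ by a small constant. The current record, $59/48+\eps$, combines an algorithm of Jabal Ameli~\cite{Ame26} with the PTAS of Noguchi and Terao~\cite{NT26} for 2-matchings without triangles and squares. Jabal Ameli also identifies $11/9$ as the threshold of the credit scheme behind that result.

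\subsection{Our Result}

We improve the ratio to $6/5+\eps$, which is below this threshold.

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$, the 2-ECSS problem has a deterministic polynomial-time $(\frac65+\eps)$-approximation algorithm.
\end{theorem}

The proof is self-contained. As in other algorithms that enumerate exchanges of bounded size, the exponent of the running time depends on $\eps$, and we make no attempt to keep it small. Our second result shows that the analysis of the search is tight. The term $K$-optimal is defined in Section~\ref{sec:search}. In particular, it implies that no exchange of at most $K$ edges gives a smaller solution.

\begin{theorem}\label{thm:tight}
For every $K$ there are arbitrarily large Hamiltonian graphs, on $n$ vertices, that have a $K$-optimal 2EC spanning subgraph with $\frac65n$ edges.
\end{theorem}

Theorem~\ref{thm:tight} concerns our search only. We do not know whether a different algorithm achieves a ratio below $6/5$.

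\subsection{Our Techniques}

The algorithm has three steps. First, we remove all vertex sets of bounded size that are much larger than their neighborhood. This extends the removal of large $3$- and $4$-vertex cuts in~\cite{GHL24,HLL26}, and the possibility of excluding larger cuts is already noted in~\cite{GHL24}. We can afford a crude threshold, so no case analysis is needed. Second, we run a local search on a relaxation in which only small vertex sets need two outgoing edges. Third, we cover the remaining bridges. By the first step, this takes few edges.

The main work is to compare a local optimum $F$ with an optimal solution $O$. Here we use an idea of Noguchi and Terao~\cite{NT26}. In the analysis only, we apply to $F$ exchanges that preserve its size and bring it closer to $O$, in a bounded number of parallel rounds. A small improving exchange for the resulting solution could be pulled back to one for $F$. So we may assume that almost no size-preserving exchange towards $O$ is available. Our relaxation is designed so that this argument applies to cut constraints and to graphs of unbounded degree.

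We then decompose $F$ along its 2-edge cuts into disjoint \emph{pieces} of bounded size. Let $I$ be the number of edges of $O$ that lie inside pieces. Up to small error terms, we prove
\[
|F|-|O|\le |O|-I \qquad\text{and}\qquad 4\,(|F|-|O|)\le I .
\]
The first inequality holds because we cannot gain by replacing $F$ with $O$ on a piece. The second holds because an edge of $F\setminus O$ at the end of a path can be exchanged for an edge of $O$, possibly after a rotation in the style of P\'osa~\cite{Pos76}, unless $O$ has several edges among the vertices of that path. The sum of the two inequalities gives the ratio $6/5$.

\subsection{Additional Related Work}

\paragraph{Local search.}
Local search gives approximation schemes for 2-matchings without triangles~\cite{BGJ26} and without triangles and squares~\cite{NT26}. Berman and Karpinski~\cite{BK06} used it, with tie-breaking among solutions of equal size, to approximate $(1,2)$-TSP within $8/7$. A recent analysis of $k$-Opt for that problem~\cite{kOpt26} also extracts a bounded improving move from a sequence of neutral moves. In network design, Traub and Zenklusen~\cite{TZ22} apply non-oblivious local search to tree augmentation and Steiner tree.

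\paragraph{Cuts and bridges.}
Our beads and segments are a bounded-size version of the cactus representation of minimum cuts~\cite{DKL76}. We prove the few properties that we need. Exchanges that add edges while deleting an edge of a path also appear in the bridge covering of~\cite{GGJ23,Ame26}.

\subsection{Organization of the Paper}

Section~\ref{sec:prelim} fixes the notation. Sections~\ref{sec:structured}, \ref{sec:search}, and~\ref{sec:bridges} describe the three steps of the algorithm. Section~\ref{sec:analysis} analyzes local optima and proves Theorem~\ref{thm:main}. Section~\ref{sec:tight} proves Theorem~\ref{thm:tight}, and Section~\ref{sec:conclusion} concludes.

\section{Preliminaries}\label{sec:prelim}

Graphs may have parallel edges, and a single vertex counts as 2EC. Let $G=(V,E)$ be 2EC and let $n=|V|$. We identify an edge set $F\subseteq E$ with the spanning subgraph $(V,F)$, and call it a 2-ECSS of $G$ if it is 2EC. The minimum size of a 2-ECSS is $\opt(G)$. For $n\ge2$ we have $\opt(G)\ge n$, and every inclusion-wise minimal 2-ECSS has at most $2n$ edges.

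For $U\subseteq V$, let $F[U]$ be the set of edges of $F$ with both ends in $U$, and let $\delta_F(U)$ be the set of those with exactly one end in $U$. We write $d_F(U)=|\delta_F(U)|$ and $F(U)=F[U]\cup\delta_F(U)$. The set of vertices outside $U$ that have a neighbor in $U$ in $G$ is $\Gamma(U)$.

The \emph{blocks} of $F$ are the vertex sets of the components that remain when all bridges of $F$ are deleted. Contracting the blocks gives the \emph{bridge forest} of $F$, whose vertices we call nodes. If $F$ is connected and has a bridge, then adding another edge of $G$ across the corresponding cut destroys this bridge and creates no new one.

We fix $\eps\in(0,1]$ and the constants
\[
\ell=\lceil 11/\eps\rceil,\qquad C=360\,\ell^3,\qquad q=\ell\, C .
\]

\section{Reduction to Structured Graphs}\label{sec:structured}

\begin{definition}[structured graph]
A 2EC graph is \emph{structured} if it has more than $2q$ vertices, no self-loops, and at most two edges between any two vertices, and if $|D|<20\,|\Gamma(D)|$ for every nonempty vertex set $D$ with $|D|\le 2q$.
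\end{definition}

\begin{lemma}\label{lem:reduction}
Let $\alpha\ge\frac65$. A deterministic polynomial-time $\alpha$-approximation for 2-ECSS on structured graphs yields one on all 2EC graphs.
\end{lemma}

\begin{proof}
A minimal 2-ECSS contains neither a self-loop nor three parallel edges, so we delete self-loops and surplus parallel edges. If $n\le 2q$, we solve the instance by enumeration. If $G$ is structured, we call the given algorithm. Otherwise we find by enumeration a nonempty set $D$ with $|D|\le2q$ and $|D|\ge20|X|$, where $X=\Gamma(D)\neq\emptyset$.

Let $E_1=E(D)$ and $E_2=E\setminus E_1$. Obtain $G_1$ from $G$ by contracting all edges of $E_2$, and $G_2$ by contracting all edges of $E_1$. Contraction preserves 2-edge-connectivity. Hence both graphs are 2EC, and $\opt(G_1)+\opt(G_2)\le\opt(G)$. The graph $G_1$ has more than $|D|$ and at most $|D|+|X|$ vertices. So $\opt(G_1)\ge|D|$, and we can compute an optimal solution $H_1\subseteq E_1$ of $G_1$. The graph $G_2$ has fewer vertices than $G$, and we recursively compute an $\alpha$-approximate solution $H_2\subseteq E_2$ for it.

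In $G$, the edges of $H_1$ connect every vertex of $D$ to $X$, and the edges of $H_2$ connect every vertex of $V\setminus D$ to $X$. Thus, for $i\in\{1,2\}$, there is a set $J_i\subseteq E_i$ of at most $|X|$ edges such that $H_i\cup J_i$ has the same components as $E_i$. The set $H=H_1\cup J_1\cup H_2\cup J_2$ is connected. For $e\in H_1$, the ends of $e$ are connected in $(H_1\setminus\{e\})\cup E_2$, and therefore in $H\setminus\{e\}$. The same argument applies to $e\in H_2$. So all bridges of $H$ lie in $J_1\cup J_2$, and at most $2|X|$ further edges make $H$ 2EC. Since $4|X|\le|D|/5\le(\alpha-1)\opt(G_1)$, the result has at most
\[
\opt(G_1)+4|X|+\alpha\cdot\opt(G_2)\le\alpha\cdot\opt(G)
\]
edges. There is only one recursive call, so the running time is polynomial.
\end{proof}

From now on, until Section~\ref{sec:tight}, $G$ is structured.

\section{Local Search}\label{sec:search}

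For $U\subseteq V$ define the \emph{requirement}
\[
\rho(U)=\begin{cases}2&\text{if }|U|\le q,\\ 1&\text{if }q<|U|\le 2q,\\ 0&\text{otherwise.}\end{cases}
\]
Note that $\rho(U)\ge\rho(W)$ whenever $U\subseteq W$.

\begin{definition}[local solution]
Let $F\subseteq E$ and $R\subseteq V$. The vertices of $R$ are called \emph{roots}, and a vertex set is \emph{free} if it is nonempty and contains no root. The pair $(F,R)$ is a \emph{local solution} if $d_F(U)\ge\rho(U)$ for every free set $U$. Its \emph{cost} is $|F|+C|R|$.
\end{definition}

Roots allow the search to replace a large part of the solution at a bounded extra cost. The two thresholds in $\rho$ allow it to attach part of a component to another component.

\begin{definition}[move]
A \emph{move} for a local solution $(F,R)$ is a triple $(D,A,R')$ with $D\subseteq F$, $A\subseteq E\setminus F$, $R'\subseteq V$, and $|R'|\le2$, such that $((F\setminus D)\cup A,\,R\cup R')$ is a local solution. The move \emph{changes} the edges of $D\cup A$, and its \emph{size} is $|D|+|A|$. It is \emph{improving} if it decreases the cost. A local solution is \emph{$K$-optimal} if it has no improving move of size at most $K$. An edge set $F$ is $K$-optimal if $(F,\emptyset)$ is.
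\end{definition}

The search starts from $(F,\emptyset)$, where $F$ is a minimal 2-ECSS. This is a local solution because $n>2q$. It then applies improving moves of size at most $K$ for as long as one exists, where $K=K(\eps)$ is the constant of Lemma~\ref{lem:local-opt} below. The cost is a nonnegative integer that starts at no more than $2n$, and each iteration takes polynomial time. We thus obtain in polynomial time a $K$-optimal local solution of cost at most $2n$. Any local solution of cost at most $2n$ satisfies
\begin{equation}\label{eq:basic}
|F|\le2n\qquad\text{and}\qquad |R|\le 2n/C .
\end{equation}

\section{Bridge Covering}\label{sec:bridges}

We now turn a local solution into a feasible one. This is the only place where we use the bound on neighborhoods in structured graphs.

\begin{lemma}\label{lem:bridges}
Given a local solution $(F,R)$ of cost at most $2n$, we can compute in polynomial time a 2-ECSS of $G$ with at most $|F|+9n/\ell$ edges.
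\end{lemma}

\begin{proof}
A nonempty set $U$ with $d_F(U)\le1$ contains a root or has more than $q$ vertices. So there are at most $t=n/q+|R|\le 3n/C$ pairwise disjoint such sets. In particular, at most $t\le n/\ell$ edges make $F$ connected, and we add them. Next, as long as some edge of $G$ reduces the number of bridges by at least $\ell$, we add it. This happens at most $n/\ell$ times.

Let $T$ be the bridge forest of the resulting graph, which is a tree. It has at most $t$ leaves, and every edge of $G$ joins blocks at distance less than $\ell$ in $T$. We show that $T$ has at most $7n/\ell$ edges. Adding one more edge for each of them then proves the lemma.

Split $T$ at its nodes of degree other than two into at most $2t$ paths. Let $M=360\ell^2$. On each path, group the inner nodes into \emph{runs} of $M$ consecutive nodes, leaving fewer than $M$ nodes over. We claim that the blocks of each run contain at least $\ell M=C$ vertices in total.

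Suppose that some run contains fewer. Divide its first third and its last third into $120\ell$ windows each, where a window consists of $\ell$ consecutive nodes. In each of these two thirds, choose a window that contains fewer than $C/(120\ell)=3\ell^2$ vertices. Let $D$ be the union of the blocks strictly between the two chosen windows. It includes the middle third, so $120\ell^2\le|D|<C\le 2q$. Its neighbors lie in the two windows, so $|\Gamma(D)|<6\ell^2$. This is impossible in a structured graph.

Hence there are at most $n/(\ell M)$ runs, and $T$ has at most $n/\ell+2tM\le 7n/\ell$ edges.
\end{proof}

\section{Analysis of Local Optima}\label{sec:analysis}

It remains to bound the size of a local optimum.

\begin{lemma}\label{lem:local-opt}
There is a constant $K=K(\eps)$ such that every $K$-optimal local solution $(F,R)$ of cost at most $2n$ satisfies $|F|\le\frac65\opt(G)+2n/\ell$.
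\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
On a structured graph, run the search of Section~\ref{sec:search} and apply Lemma~\ref{lem:bridges} to its result. By Lemma~\ref{lem:local-opt}, we obtain a 2-ECSS with at most $\frac65\opt(G)+11n/\ell\le(\frac65+\eps)\opt(G)$ edges. Lemma~\ref{lem:reduction} extends this guarantee to all 2EC graphs.
\end{proof}

For the proof of Lemma~\ref{lem:local-opt}, fix a minimum 2-ECSS $O$. We have $|O|\le 2n$, and $d_O(U)\ge2$ for every nonempty set $U$ of at most $2q$ vertices. We first define the size-preserving moves used in the analysis and a decomposition of a local solution. We then state three lemmas that imply Lemma~\ref{lem:local-opt}.

\begin{definition}[petal]
A \emph{petal} of a local solution $(F,R)$ at a vertex $a$ is a free set $S\not\ni a$ with $|S|\le q$ such that $\delta_F(S)$ consists of exactly two edges, both incident with $a$.
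\end{definition}

A petal induces a connected subgraph of $F$, because each of its components would need two outgoing edges.

\begin{definition}[sideways move]
Let $S$ be a nonempty set of at most $q$ vertices. A move $(D,A,\emptyset)$ with $|D|=|A|\le2$ and $D\cup A\subseteq E(S)$ is a \emph{sideways move with site $S$} if it is of one of the following types.
\begin{enumerate}[Type 1:]
\item It increases $|F\cap O|$.
\item The set $S$ is a petal at a vertex $a$, the set $D$ consists of one edge of $\delta_F(S)\cap O$, and $A$ consists of one edge of $O$ between $S$ and $V\setminus(S\cup\{a\})$.
\end{enumerate}
\end{definition}

\begin{definition}[stable]
A local solution is \emph{stable} if it has cost at most $2n$, it is $72q^2$-optimal, and there is a set $Z$ of at most $n/q^3$ vertices that meets every site of every sideways move.
\end{definition}

\paragraph{Beads and segments.}
Let $(F,R)$ be a local solution. A \emph{bead} is a free set $B$ such that $|B|\le q$, $d_F(B)=2$, and $(B,F[B])$ is 2EC. For example, a vertex of degree two that is not a root forms a bead.

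\begin{proposition}\label{prop:laminar}
Any two beads are disjoint or nested. If $B'\subsetneq B$ are beads, then $\delta_F(B')\subseteq F[B]$.
\end{proposition}

\begin{proof}
Let $B$ and $B'$ be beads such that $B\cap B'$ and $B\setminus B'$ are nonempty. Since $B$ is 2EC, at least two edges join these two sets, and they make up all of $\delta_F(B')$. This proves the second claim. If $B'\setminus B$ is also nonempty, then by symmetry no edge of $F$ leaves $B\cup B'$. This is impossible for a free set of at most $2q$ vertices.
\end{proof}

Let $P$ be a bead or $P=V$. The \emph{children} of $P$ are the maximal beads properly contained in $P$. The \emph{kernel} $X(P)$ is the set of vertices of $P$ that lie in no child. If $P$ is a bead, then both edges of $\delta_F(P)$ have their inner end in $X(P)$, by Proposition~\ref{prop:laminar}.

Contract the children of $P$ in $(P,F[P])$. Each becomes a node of degree two. So the edges of the contracted graph split into \emph{segments} of $P$ and \emph{rings}. A segment is a sequence
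\[
\sigma=(e_0,B_1,e_1,\dots,B_m,e_m),\qquad m\ge0,
\]
that leads from a vertex $x\in X(P)$ through distinct children $B_1,\dots,B_m$ to a vertex $x'\in X(P)$, possibly with $x=x'$. A ring is a cycle of children only. Rings occur only for $P=V$. They are free components of $F$, so they have more than $2q$ vertices.

We call $x,x'$ the \emph{ends} and $e_0,e_m$ the \emph{end edges} of $\sigma$, and we write $S=B_1\cup\dots\cup B_m$ for its vertex set. The edges $e_i$ are either all bridges of $F$ or all non-bridges. The segment is \emph{regular} if they are non-bridges and $|S|\le q$. Every segment of a bead is regular.

Let $F^\sigma=F\setminus(F(S)\cup\{e_0\})$ be the edge set left after deleting $\sigma$. No edge of $F^\sigma$ is incident with $S$. Hence
\begin{equation}\label{eq:restrict}
d_{F'}(W)\ge d_{F^\sigma}(W\setminus S)\qquad\text{for all }F'\supseteq F^\sigma\text{ and }W\subseteq V .
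\end{equation}

\begin{proposition}\label{prop:cuts}
Let $\sigma$ be a segment and let $U\subseteq V\setminus S$ be free.
\begin{enumerate}[(a)]
\item If $U$ contains neither end of $\sigma$, then $d_{F^\sigma}(U)=d_F(U)$.
\item If $U$ contains both ends, then $d_{F^\sigma}(U)=d_F(U\cup S)$.
\item If $U$ contains one end but not the other, then $d_{F^\sigma}(U)=d_F(U)-1$. If moreover $|U|\le q$, then $d_{F^\sigma}(U)\ge2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Only the last claim is not immediate. Let $\sigma$ be a segment of $P$, and let $U$ be a smallest counterexample, say with $x\in U$ and $x'\notin U$. Then $d_F(U)=2$. If $(U,F[U])$ is not 2EC, split $U$ into nonempty sets $U_1\ni x$ and $U_2$ that are joined by at most one edge. We have $d_F(U_1)+d_F(U_2)\le4$ and $d_F(U_2)\ge2$, so $U_1$ is a smaller counterexample. Thus $U$ is a bead. It contains $x\in X(P)$, so Proposition~\ref{prop:laminar} gives $U\supseteq P$. This contradicts $x'\notin U$.
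\end{proof}

\paragraph{Pieces.}
A free set $U$ is \emph{fragile} if $|U|\le3q$ and $d_F(U)\le1$. A fragile set has more than $q$ vertices. It is connected in $F$, since otherwise one of its components would have more than $2q$ vertices and another more than $q$. So it is a component of $F$ or one side of a bridge. Consequently, two fragile sets that intersect are either nested or together form a component of $F$.

The \emph{tips} are the free components of $F$ with at most $6q$ vertices, together with the maximal fragile sets outside these components. The tips are pairwise disjoint, and every fragile set lies in a tip. Each tip has more than $q$ and at most $6q$ vertices, and at most one outgoing edge of $F$. In particular, a bead lies inside a tip or is disjoint from all tips.

The children of $V$ outside the tips form maximal paths and cycles, which we call \emph{chains}. A chain is \emph{plain} if it has at most $q$ vertices and no edge of $F$ joins it to a tip. A plain chain is the vertex set of a segment of $V$ with both ends outside the tips. We cut every other chain greedily into groups of consecutive beads, so that each group has at most $2q$ vertices and each group but the last has more than $q$.

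These groups and the tips are the \emph{patches}. Every patch $U$ satisfies $|U|\le 6q$ and $d_F(U)\le2$. At most $n/q$ patches have more than $q$ vertices. Any other patch is the last group of a chain that has more than $q$ vertices or is joined to a tip. So there are at most $3n/q$ patches.

The \emph{pieces} are the patches and the plain chains. They are pairwise disjoint, and every child of $V$ lies in one piece. The vertex set of a regular segment of $V$ with $m\ge1$ also lies in one piece. Indeed, an edge that leaves a tip is a bridge, so this set lies in a tip or is a plain chain. We define
\[
I=\sum_{U\text{ a piece}}|O[U]| .
\]

\begin{lemma}\label{lem:stable}
There is a constant $K=K(\eps)$ such that for every $K$-optimal local solution $(F_0,R)$ of cost at most $2n$ there is a stable local solution $(F,R)$ with $|F|=|F_0|$.
\end{lemma}

\begin{lemma}\label{lem:outer}
Every stable local solution $(F,R)$ satisfies $|F|-|O|\le|O|-I+6n/\ell$.
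\end{lemma}

\begin{lemma}\label{lem:inner}
Every stable local solution $(F,R)$ satisfies $4(|F|-|O|)\le I+2n/\ell$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:local-opt}]
By Lemma~\ref{lem:stable} we may assume that $(F,R)$ is stable. Adding the inequalities of Lemmas~\ref{lem:outer} and~\ref{lem:inner} gives $5(|F|-|O|)\le|O|+8n/\ell$.
\end{proof}

The next three subsections prove the three lemmas.

\subsection{Proof of Lemma~\ref{lem:stable}}

The proof follows the scheme of parallel rounds of Noguchi and Terao~\cite{NT26}. They work in a graph of maximum degree four, where distant exchanges cannot interfere. Our degrees are unbounded, so we first show that the validity of a move depends on few edges. Let $c=(4q)^{2q+1}$.

\begin{lemma}\label{lem:footprint}
Every move $(D,A,R')$ of size $s$ for $(F,R)$ has a \emph{footprint}. This is a set $Y\supseteq D\cup A$ of at most $3cs$ edges such that $(D,A,R')$ is also a move for every local solution $(F'',R)$ with $F''\cap Y=F\cap Y$.
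\end{lemma}

\begin{proof}
Let $F'=(F\setminus D)\cup A$. Each vertex \emph{selects} $4q$ of its edges in $F'$, or all of them if it has fewer. A \emph{step} leads from a vertex along an edge that it selects. For a vertex $u$, let $Y_u$ consist of the edges selected by the vertices that can be reached from $u$ in fewer than $2q$ steps. Then $|Y_u|\le c$.

We claim that $d_{Y_u}(W)\ge\rho(W)$ for every set $W\ni u$ that is disjoint from $R\cup R'$. We may assume $|W|\le 2q$. Let $W_0$ be the set of vertices that can be reached from $u$ by steps within $W$. All edges selected by vertices of $W_0$ lie in $Y_u$. A vertex of $W$ has at most $4q-2$ edges inside $W$. So if some vertex of $W_0$ selects $4q$ edges, then two of them leave $W$. Otherwise the vertices of $W_0$ select all their edges in $F'$. Then every edge of $\delta_{F'}(W_0)$ lies in $Y_u$ and leaves $W$, which gives $d_{Y_u}(W)\ge\rho(W_0)\ge\rho(W)$.

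Let $Y$ be the union of $D$, $A$, and the sets $Y_u$ for all ends $u$ of edges of $D$. If $F''\cap Y=F\cap Y$, then $(F''\setminus D)\cup A$ contains all these sets $Y_u$. Consider a nonempty set $W$ disjoint from $R\cup R'$. If it contains such a vertex $u$, then its requirement is met by the claim. Otherwise it keeps all its outgoing edges of $F''$.
\end{proof}

A sideways move of type~2 does not change $|F\cap O|$. We measure its progress by the potential
\[
\Lambda(F)=\sum_{S\text{ a petal of }(F,R)}2^{q|S|}.
\]
A petal at $a$ is a component of $F-a$, so it is determined by one edge of $F$ and one end of that edge. Thus $0\le\Lambda(F)\le 2|F|\cdot 2^{q^2}\le 4n\cdot2^{q^2}$.

\begin{lemma}\label{lem:petal}
A sideways move of type~2 decreases $\Lambda$ by at least one.
\end{lemma}

\begin{proof}
Let the site $S$ be a petal at $a$, let $e$ be the deleted edge, and let $F'$ be the new edge set. The set $S$ is not a petal of $F'$, because its two outgoing edges now have different outer ends. We show that every petal $T\not\subseteq S$ of $F'$ is also a petal of $F$. This suffices, because the proper subsets of $S$ contribute less than $2^{q|S|}$ in total.

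Let $T$ be a petal of $F'$ at $v$, and let $U=T\setminus S\neq\emptyset$. One of the cuts $\delta_F(U)$ and $\delta_F(U\cup S)$ has no edge incident with $S$, namely the first if $a\notin U$ and the second if $a\in U$. This cut is nonempty, since $U\cup S$ is free and has at most $2q$ vertices. Its edges belong to $\delta_{F'}(T)$, and so $v\notin S$.

Suppose that $v=a$ and $S\subseteq T$. Then one of the two edges of $\delta_{F'}(T)$ joins $S$ to $a$. It follows that $d_F(U)\le1$, which is impossible.

In all other cases $e$ does not leave $T$. Indeed, if $v=a$, then the connected set $S$ is disjoint from $T$, and $a\notin T$. If $v\ne a$, then $S\cup\{a\}$ is connected in $F'$ and avoids $v$, so it lies in $T$ or is disjoint from $T$. Hence $\delta_F(T)\subseteq\delta_{F'}(T)$. Equality holds because $d_F(T)\ge2$, so $T$ is a petal of $F$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stable}]
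We construct local solutions $(F_1,R),(F_2,R),\dots$ with $|F_i|=|F_0|$ in rounds. Given $F_{i-1}$, choose a maximal family of sideways moves with pairwise disjoint sites. If it has fewer than $n/q^4$ members, we stop. The union $Z$ of their sites then has at most $n/q^3$ vertices and meets every site of every sideways move.

Otherwise keep at least $n/(2q^4)$ members of the same type, and fix a footprint of at most $12c$ edges for each. Two of these moves \emph{conflict} if an edge in the footprint of one is incident with the site of the other. Each footprint is incident with at most $24c$ sites, so the conflict graph has average degree at most $48c$. Hence there is a conflict-free subfamily $\mathcal M_i$ of at least $\gamma n$ moves, where $\gamma=1/(98cq^4)$.

A move of $\mathcal M_i$ changes only edges incident with its own site. So it changes no edge in the footprint of another member, and no edge incident with the site of another member. By Lemma~\ref{lem:footprint}, the moves of any subfamily of $\mathcal M_i$ can be applied one after another, and each of them is still a sideways move of its type when it is applied. Let $F_i$ be the result of applying all of $\mathcal M_i$.

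A round of type~1 increases $|F\cap O|\le2n$ by at least $\gamma n$. A round of type~2 preserves $|F\cap O|$, and by Lemma~\ref{lem:petal} it decreases $\Lambda$ by at least $\gamma n$. So the process stops after at most
\[
\tau=\big\lceil(2/\gamma+1)(4\cdot2^{q^2}/\gamma+1)\big\rceil
\]
rounds. This bound depends only on $\eps$. We set $K=72q^2(1+12c)^{\tau}$.

It remains to show that the last solution is $72q^2$-optimal. Suppose that $(F_i,R)$ has an improving move of size $s$, with footprint $Y$. Every edge is changed by at most one move of $\mathcal M_i$, so at most $3cs$ of these moves change an edge of $Y$. Apply only those to $F_{i-1}$. The result is a local solution of the same cost that agrees with $F_i$ on $Y$, so the improving move applies to it. Together, these changes form an improving move for $(F_{i-1},R)$ of size at most $(1+12c)s$. By induction, an improving move of size at most $72q^2$ for the last solution yields one of size at most $K$ for $(F_0,R)$. This contradicts the $K$-optimality of $(F_0,R)$.
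\end{proof}

\subsection{Proof of Lemma~\ref{lem:outer}}

We try to replace $F(U)$ by $O(U)$ for a piece $U$. We have $|F(U)|\le|U|(|U|-1)+2\le36q^2$. So if this replacement is an improving move, then its size is at most $72q^2$, which stability excludes.

\paragraph{Patches.}
Let $U$ be a patch, let $F'=(F\setminus F(U))\cup O(U)$, and let $R'$ consist of the outer ends of the at most two edges of $\delta_F(U)$. We check that $(F',R\cup R')$ is a local solution. Let $W$ be a nonempty set disjoint from $R\cup R'$ with $|W|\le2q$. If $W\subseteq U$, then $\delta_O(W)\subseteq F'$. Otherwise $W\setminus U$ is free, and no edge of $F$ joins it to $U$. Then $d_{F'}(W)\ge d_F(W\setminus U)\ge\rho(W)$. The move cannot be improving, so
\begin{equation}\label{eq:patch}
|F(U)|\le|O(U)|+2C .
\end{equation}

\paragraph{Plain chains.}
Let $\sigma$ be a segment of $V$ with $|S|\le q$ and both ends outside the tips. We allow $m=0$. We check that $F'=F^\sigma\cup O(S)$ is a local solution with the same roots. Let $W$ be free with $|W|\le2q$. If $W\subseteq S$, then $\delta_O(W)\subseteq F'$. Otherwise we apply~\eqref{eq:restrict} and Proposition~\ref{prop:cuts} to $U=W\setminus S$.
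\begin{itemize}
\item In case (a), we get $d_{F'}(W)\ge\rho(U)\ge\rho(W)$.
\item In case (b), the set $U\cup S$ is free and has at most $3q$ vertices. It is not fragile, as it contains an end of $\sigma$. So $d_{F'}(W)\ge2$.
\item In case (c), the set $U$ is not fragile, for the same reason. So $d_{F'}(W)\ge1$, and $d_{F'}(W)\ge2$ if $|W|\le q$.
\end{itemize}
The move cannot be improving. Hence $m\ge1$ and
\begin{equation}\label{eq:plain}
|F(S)|\le|O(S)| .
\end{equation}

\paragraph{Summation.}
An edge of $F$ with no end in a piece would be a segment of $V$ with $m=0$ and both ends outside the tips, which we have just excluded. Recall that there are at most $3n/q$ patches and that $q=\ell C$. By~\eqref{eq:patch} and~\eqref{eq:plain},
\[
|F|\le\sum_{U\text{ a piece}}|F(U)|\le\sum_{U\text{ a piece}}|O(U)|+\frac{6n}{\ell}.
\]
Finally, $|O(U)|=\sum_{v\in U}\deg_O(v)-|O[U]|$, so the last sum is at most $2|O|-I$. This proves Lemma~\ref{lem:outer}.\qed

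\subsection{Proof of Lemma~\ref{lem:inner}}

Let $(F,R)$ be stable, with the set $Z$ from the definition. For a segment $\sigma$ we use the following terms.
\begin{itemize}
\item A \emph{link} is an edge of $O$ between two different beads $B_i,B_j$ of $\sigma$. The number of links is $\lambda(\sigma)$.
\item An \emph{exit} of $B_i$ is an edge of $O\setminus F$ between $B_i$ and $V\setminus S$.
\item The number of end edges that are not in $O$ is $b(\sigma)$, where for $m=0$ the edge $e_0$ counts twice. We put $g(\sigma)=2-b(\sigma)$.
\end{itemize}
At least two edges of $O$ leave each bead $B_i$, and each of them is a link, an exit, or an end edge. The next lemma collects all that we need from the absence of sideways moves.

\begin{lemma}\label{lem:rotations}
Let $\sigma$ be a regular segment with $S\cap Z=\emptyset$. Then $m\ge1$, and the following statements hold, both for $\sigma$ and for its reversal.
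\begin{enumerate}[(i)]
\item If $e_0\notin O$, then $B_1$ has no exit.
\item If $e_0\notin O$, $m\ge3$, and a link joins $B_1$ and $B_m$, then $B_{m-1}$ has no exit.
\item If $x=x'$, then every exit of $B_1$ ends at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider an edge set $F'$ of the following form. If $m=0$, then $F'=F^\sigma$. If $m\ge1$, then $F'$ consists of $F^\sigma$, the sets $F[B_i]$, and $m+1$ further edges. These form a path that starts outside $S$, visits the beads $B_1,\dots,B_m$ in some order, and ends with $e_m$.

We claim that $(F',R)$ is a local solution. Let $W$ be free with $|W|\le2q$. First suppose that $W\subseteq S$. If $W$ splits one of the beads $B_i$, then two edges inside this bead leave $W$. If not, then two edges of the path leave $W$. Now suppose that $U=W\setminus S$ is nonempty, and apply~\eqref{eq:restrict} and Proposition~\ref{prop:cuts} to $U$.
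\begin{itemize}
\item In case (a), we get $d_{F'}(W)\ge\rho(U)\ge\rho(W)$.
\item In case (b) with $S\subseteq W$, we get $d_{F'}(W)\ge d_F(W)$.
\item In case (b) with $S\not\subseteq W$, some edge of $F'\setminus F^\sigma$ leaves $W$, because these edges connect $S\cup\{x'\}$. Thus $d_{F'}(W)\ge1+d_F(U\cup S)$. This is at least two if $|W|\le q$, since $U\cup S$ is then a free set of at most $2q$ vertices.
\item In case (c), the cut $\delta_F(U)$ contains an end edge, which is not a bridge. So $d_{F'}(W)\ge1$, and $d_{F'}(W)\ge2$ if $|W|\le q$.
\end{itemize}
This proves the claim.

If $m=0$, then deleting $e_0$ is an improving move, so $m\ge1$. By the claim, replacing $e_0$ with an exit of $B_1$ is a move. If $e_0\notin O$, it is a sideways move of type~1 with site $S$. If $e_0\in O$, $x=x'$, and the exit does not end at $x$, it is a sideways move of type~2 with site $S$. Both are excluded by $S\cap Z=\emptyset$, which proves (i) and (iii).

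For (ii), let $f$ be the link and suppose that $B_{m-1}$ has an exit $f'$. We have $f\notin F$ because $m\ge3$. Replace $e_0$ and $e_{m-1}$ with $f$ and $f'$. The new path starts with $f'$ and visits $B_{m-1},B_{m-2},\dots,B_1,B_m$, so this is a move. It adds two edges of $O$ and deletes at most one. Hence it is a sideways move of type~1 with site $S$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:links}
Every regular segment $\sigma$ with $S\cap Z=\emptyset$ satisfies $\lambda(\sigma)\ge2b(\sigma)$.
\end{lemma}

\begin{proof}
Suppose that $b(\sigma)=1$, say $e_0\notin O$. Then $B_1$ has no exit by Lemma~\ref{lem:rotations}(i). As $d_O(S)\ge2$, some other bead has an exit, so $m\ge2$. Therefore all edges of $O$ that leave $B_1$ are links, and $\lambda(\sigma)\ge2$.

Suppose that $b(\sigma)=2$. Then some bead has an exit, and every bead without an exit is incident with at least two links. Neither $B_1$ nor $B_m$ has an exit, so $m\ge3$. If no link joins $B_1$ and $B_m$, then $\lambda(\sigma)\ge4$. Otherwise $B_2$ and $B_{m-1}$ have no exit either, by Lemma~\ref{lem:rotations}(ii). Then $m\ge5$, and four different beads are each incident with at least two links. Again $\lambda(\sigma)\ge4$.
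\end{proof}

For $U\subseteq V$ define
\[
N(U)=\sum_{v\in U}\big(\deg_F(v)-\deg_O(v)\big)\qquad\text{and}\qquad\val(U)=|O[U]|-2N(U).
\]
Thus $N(V)=2(|F|-|O|)$, and every segment satisfies
\begin{equation}\label{eq:val}
\val(S)=\lambda(\sigma)+\sum_{i=1}^m\val(B_i).
\end{equation}

\begin{lemma}\label{lem:beads}
Every bead $B$ with $B\cap Z=\emptyset$ satisfies $\val(B)\ge0$.
\end{lemma}

\begin{proof}
We use induction on $|B|$. Let $X=X(B)$, and let $\sigma_1,\dots,\sigma_r$ be the segments of $B$, where $r=0$ is possible. They are regular and avoid $Z$, so each contains a bead. Write $S_j,\lambda_j,b_j,g_j$ for the quantities associated with $\sigma_j$. Let $w_j$ be the number of exits of beads of $\sigma_j$ that end in $X$. Further let
\[
h=|\delta_F(B)\cap O|\qquad\text{and}\qquad w=\sum_{v\in X}\deg_{O\setminus F}(v).
\]
The edges of $F$ at $X$ are the end edges of the segments and the two edges of $\delta_F(B)$. Hence
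\[
N(X)=\sum_j b_j+(2-h)-w\qquad\text{and}\qquad\sum_{v\in X}\deg_O(v)=\sum_jg_j+h+w .
\]
Moreover, $|O[B]|\ge\sum_j(|O[S_j]|+g_j+w_j)$. The induction hypothesis and~\eqref{eq:val} give $\val(S_j)\ge\lambda_j$. Combining these facts, we obtain
\begin{equation}\label{eq:bead}
\val(B)\ge\sum_js_j+2w+2h-4,\qquad\text{where } s_j=\lambda_j-2b_j+g_j+w_j .
\end{equation}
By Lemma~\ref{lem:links}, $s_j\ge g_j\ge0$ for all $j$.

\medskip\noindent\textbf{Case 1: $|X|\ge2$.}
We have $\sum_jg_j+h+w\ge2|X|\ge4$, so $\val(B)\ge0$ by~\eqref{eq:bead}.

\medskip\noindent\textbf{Case 2: $X=\{a\}$.}
Every segment of $B$ has both ends at $a$. By Lemma~\ref{lem:rotations}(iii), all exits of its first and last bead end at $a$. Call $\sigma_j$ \emph{poor} if $s_j<2g_j$. Since $s_j=\lambda_j+w_j+3g_j-4$, a poor segment satisfies
\[
g_j\ge1\qquad\text{and}\qquad\lambda_j+w_j\le3-g_j .
\]
We claim that for each poor segment $\sigma_j=(e_0,B_1,\dots,B_m,e_m)$ there is a set $U_j$ with $B_1\cup B_m\subseteq U_j\subseteq S_j$ such that all edges of $\delta_O(U_j)$ end at $a$.

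\medskip\noindent\textbf{Case 2.1: $g_j=1$.}
We show that this case does not occur. Say $e_0\notin O$. As in the proof of Lemma~\ref{lem:links}, we have $m\ge2$, and $B_1$ has no exit and is incident with at least two links. Since $\lambda_j+w_j\le2$, these are the only two links, and $w_j=0$. So $B_m$ has no exit either. Besides $e_m$, another edge of $O$ leaves $B_m$, and it must be a link to $B_1$. If $m=2$, then $\delta_O(S_j)=\{e_m\}$, which is impossible. If $m\ge3$, then $B_{m-1}$ is incident with at most one link and with no end edge. So it has an exit, contrary to Lemma~\ref{lem:rotations}(ii).

\medskip\noindent\textbf{Case 2.2: $g_j=2$.}
If $m=1$, take $U_j=B_1$. If $m\ge2$, then each of $B_1$ and $B_m$ is left by an edge of $O$ that is not an end edge. Such an edge is a link or an exit to $a$. Since $\lambda_j+w_j\le1$, there is only one such edge in total, and it joins $B_1$ and $B_m$. Take $U_j=B_1\cup B_m$. This proves the claim.

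\medskip
Let $U$ be the union of $\{a\}$ and the sets $U_j$ of all poor segments. At least two edges of $O$ leave $U$. By the claim, they are incident with $a$ and are not end edges of poor segments. Therefore
\[
\sum_{\sigma_j\text{ not poor}}g_j+h+w\ge2 .
\]
We have $s_j\ge2g_j$ for the segments that are not poor, and $s_j\ge0$ for the others. So~\eqref{eq:bead} gives $\val(B)\ge0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:inner}]
We first count the segments of $V$ that are not regular. At most $n/q$ of them have more than $q$ vertices. The others consist of bridges. In the bridge forest of $F$, suppress all nodes that are beads, which have degree two. Each segment of bridges becomes a different edge of the resulting forest. A remaining node of degree at most two contains a root or has more than $q$ vertices, since otherwise it would be a bead. A forest has at most twice as many edges as nodes of degree at most two. By~\eqref{eq:basic}, the number of segments of $V$ that are not regular is thus at most
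\[
n/q+2(n/q+|R|)\le7n/C .
\]

Every edge of $F$ at $X(V)$ is an end edge of a segment of $V$. Hence $N(X(V))\le\sum_\sigma b(\sigma)$, where the sum is over all segments of $V$. Let $\mathcal B$ be the set of children of $V$ that lie in no regular segment of $V$. Then
\begin{equation}\label{eq:total}
2(|F|-|O|)=N(V)\le\sum_{\substack{\sigma\text{ regular}\\ \text{segment of }V}}\big(N(S)+b(\sigma)\big)+\sum_{B\in\mathcal B}N(B)+\frac{14n}{C}.
\end{equation}

If a regular segment avoids $Z$, then~\eqref{eq:val} and Lemmas~\ref{lem:links} and~\ref{lem:beads} give $\val(S)\ge2b(\sigma)$. This means $N(S)+b(\sigma)\le\frac12|O[S]|$. If $B\in\mathcal B$ avoids $Z$, then $N(B)\le\frac12|O[B]|$ by Lemma~\ref{lem:beads}. The sets $S$ and $B$ in~\eqref{eq:total} are pairwise disjoint, and each lies in one piece. So the terms whose sets avoid $Z$ sum to at most $I/2$.

There are at most $|Z|\le n/q^3$ other terms. Each belongs to a set with at most $q$ vertices and two outgoing edges of $F$, so it is at most $2q(q-1)+4\le2q^2$. Altogether,
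\[
2(|F|-|O|)\le\frac I2+\frac{2n}{q}+\frac{14n}{C}\le\frac I2+\frac n\ell .\qedhere
\]
\end{proof}

\section{A Tight Example}\label{sec:tight}

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
Let $\Delta$ be a 4-regular graph on $p$ nodes that has girth greater than $K+18$ and is the union of two Hamiltonian cycles $H_1$ and $H_2$. Such graphs exist for all large $p$. Indeed, a random 4-regular graph has girth above any fixed bound with probability bounded away from zero~\cite{Bol80}, and it decomposes into two Hamiltonian cycles with probability tending to one~\cite{KW01}.

Obtain $G$ by replacing each node of $\Delta$ with a \emph{gadget}, which is a 5-cycle $a\,u\,t\,t'\,u'$. The two edges of $H_1$ at the node are attached to $a$. Of the two edges of $H_2$, one is attached to $t$ and the other to $t'$. Thus $n=5p$. The paths $t\,u\,a\,u'\,t'$ together with $H_2$ form a Hamiltonian cycle of $G$. Let $F$ consist of all the 5-cycles and $H_1$. This is a 2-ECSS with $6p$ edges.

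Suppose that $(F,\emptyset)$ has an improving move of size at most $K$. Apply it, and then add the at most $9<C$ missing edges incident with each gadget that contains a root. We obtain an edge set $F'$ with $|F'|<|F|$ that differs from $F$ in at most $K+18$ edges. In $F'$, every vertex has degree at least two, and at least two edges leave every gadget.

Let $A=F'\setminus F\subseteq H_2$, and let $U$ be the set of gadgets incident with $A$. The vertices $u$ and $u'$ have degree two in $G$. So $F\setminus F'$ consists of some number $i$ of edges of $H_1$ and some number $j$ of edges $tt'$. A deleted edge of $H_1$ joins two gadgets of $U$. By the choice of the girth, these edges and $A$ form a forest on $U$, which gives $|A|+i\le|U|$. A gadget that loses its edge $tt'$ is incident with two edges of $A$, which gives $2|A|\ge|U|+j$. Together, these imply $|A|\ge i+j$, contradicting $|F'|<|F|$.
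\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that local search on the cut constraints of small vertex sets, preceded by one reduction rule and followed by a greedy repair, approximates 2-ECSS within $6/5+\eps$. The constant $6/5$ is exact for this search, so a better ratio requires a different objective or a different algorithm.

The tight example consists of 5-cycles that hang at cut vertices of the solution. A natural next step is an objective that penalizes such cycles. The difficulty is that a sideways move can create one, and would then no longer preserve the cost. Whether this can be overcome remains open.

\end{document}
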